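\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Semi-continuity of minimal log discrepancies of foliations]
{Minimal log discrepancies of foliations are lower semi-continuous on all normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
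\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{abstract}
We prove that the minimal log discrepancies of a foliation of any rank on any normal complex variety are lower semi-continuous, both in the point and in families of ideals. The case of the foliation with one leaf is Ambro's conjecture. It follows that the minimal log discrepancy of a foliation is at most its rank, and that its log canonical locus is Zariski open.
\end{abstract}

\maketitle

\section{Introduction}
Minimal log discrepancies (mld's) measure the singularities that occur in the minimal model program. By a theorem of Shokurov \cite{Sho}, flips terminate if mld's satisfy the ascending chain condition and are lower semi-continuous. The second property was conjectured by Ambro \cite{Amb}. Discrepancies are also defined for foliations \cite{McQ}, \cite{CS}, and this paper deals with the following extension of Ambro's conjecture. The definitions are recalled in Section \ref{ss:mld}.

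\begin{conj}[LSC conjecture for foliations]\label{conj}
Let $\cF$ be a foliation on a normal variety $X$, and $\Delta$ an effective $\R$-divisor such that $K_\cF+\Delta$ is $\R$-Cartier. Then $x\mapsto\mld_x(\cF,\Delta)$ is lower semi-continuous on the set $|X|$ of closed points.
\end{conj}

Ambro's conjecture is the case $\cF=T_X$. He proved it for threefolds and toric pairs \cite{Amb}. Jet schemes gave the smooth case \cite{EMY} and the case of local complete intersections \cite{EM}. Nakamura \cite[Theorem 1.2]{Nak} proved it, together with a version for families of ideals, for varieties with a crepant resolution by a Deligne--Mumford stack. Nakamura and Shibata \cite{NS} treated hyperquotient singularities. Recently Landi \cite{Lan} obtained it for all log pairs, using crepant resolutions by Artin stacks. For foliations, Corr\^ea \cite{Cor} studies the semi-continuity of a related invariant defined by tangential arcs.

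Our purpose is to prove both parts of Nakamura's theorem for all foliations. We assume nothing about the singularities of $X$ or $\cF$. The divisor $K_X$ need not be $\Q$-Cartier, and the leaves need not be algebraic.

\begin{thm}\label{thm:main}
Let $\cF$ be a foliation on a normal complex variety $X$, and $\Delta$ an effective $\R$-divisor such that $K_\cF+\Delta$ is $\R$-Cartier.
\begin{itemize}
\item[(i)] For every $\R$-ideal sheaf $\fa$ on $X$, the function
\[
|X|\to\R_{\ge0}\cup\{-\infty\};\qquad x\mapsto\mld_x(\cF,\Delta,\fa)
\]
is lower semi-continuous.
\item[(ii)] For every $x\in|X|$, every variety $T$ and every $\R$-ideal sheaf $\fA$ on $X\times T$, the function
\[
|T|\to\R_{\ge0}\cup\{-\infty\};\qquad p\mapsto\mld_x(\cF,\Delta,\fA_p)
\]
is lower semi-continuous.
\end{itemize}
Both functions take finitely many values. In particular, Conjecture \ref{conj} holds.
\end{thm}

The first assertion below extends Shokurov's bound $\mld_x(X,\Delta)\le\dim X$, which is \cite[Corollary 1.4]{Lan}.

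\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:main} (i), we have
\[
\mld_x(\cF,\Delta,\fa)\le\operatorname{rank}\cF
\]
for every $x\in|X|$. Moreover, the union of the centers of all divisors with negative log discrepancy is Zariski closed.
\end{cor}

The proof uses neither \cite{Lan} nor any resolution of singularities or minimal model program for foliations. The role of the crepant resolution in \cite{Nak} is played by the following model, which serves for all foliations at once.

\begin{prop}\label{prop:model}
Let $X$ be a normal quasi-projective complex variety. There is a projective birational morphism $\pi\colon Y\to X$, with $Y$ $\Q$-factorial and klt, such that $a_E(\cF,\Delta)\le0$ for every $\pi$-exceptional prime divisor $E$ and all $\cF,\Delta$ as in Theorem \ref{thm:main}.
\end{prop}

This can be compared with the finer modifications known for corank one foliations on threefolds \cite{CS} and for algebraically integrable foliations \cite{ACSS}.

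We outline the rest of the argument. On a klt variety, some multiple of every arc not contained in the singular locus deforms away from that locus (Theorem \ref{thm:smooth}). This rests on the recent theorem of Z.~Xu \cite{Xu} and Chen--Tseng \cite{CT} on rational curves in the smooth locus of a klt Fano variety. It allows us to specialize a family of divisorial valuations through a family of discs that meet the singular locus only at their origin. A dimension count in the spirit of \cite{EMY} bounds the order of a volume form in the limit. Hartogs' theorem bounds the order of the form defining $\cF$. Together they show that the log discrepancy of $\cF$ does not increase (Theorem \ref{thm:spec}). Finally we need the constructibility of mld's. For $\cF=T_X$ it comes from a log resolution. In general we deduce it from Scanlon's quantifier elimination for valued differential fields.

Section 2 contains the definitions, the lemmas on arcs, and the three main results that we quote. Section 3 treats klt varieties. In Section 4 we prove Proposition \ref{prop:model}, the constructibility, and Theorem \ref{thm:main}.

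\subsection*{Notation and convention}
\begin{itemize}
\item The ground field $k$ is algebraically closed of characteristic zero. In Section 4 it is $\C$.
\item $X$ is a normal variety of dimension $n$, with smooth locus $X_\sm$.
\item A subscript $p$ denotes restriction to $X\times\{p\}$.
\item We follow \cite{Kol13} for the singularities of pairs.
\end{itemize}

\section{Preliminaries}
\subsection{Minimal log discrepancies}\label{ss:mld}
A \emph{foliation} of rank $r$ is a saturated subsheaf $\cF\subset T_X$ of rank $r$ that is closed under the Lie bracket. Choose a non-zero rational section $\xi$ of $\bigwedge^r\cF$ and put $K_\cF=-\dv\xi$. On a normal birational model $\pi\colon Y\to X$, the same $\xi$ defines $K_{\cF_Y}$ for the induced foliation $\cF_Y$. For a prime divisor $E\subset Y$, put $\epsilon(E)=0$ if $E$ is $\cF_Y$-invariant, and $\epsilon(E)=1$ otherwise.

An \emph{$\R$-ideal sheaf} is a formal product $\fa=\prod\fa_i^{\mu_i}$ of ideal sheaves with real exponents $\mu_i>0$. If $K_\cF+\Delta$ is $\R$-Cartier, the \emph{log discrepancy} at $E$ is
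\[
a_E(\cF,\Delta,\fa)=\epsilon(E)+\ord_E\bigl(K_{\cF_Y}-\pi^*(K_\cF+\Delta)\bigr)-\ord_E\fa .
\]
We omit $\Delta$ and $\fa$ when they are trivial. For a closed subset $Z\subsetneq X$, the number $\mld_Z(\cF,\Delta,\fa)$ is the infimum of $a_E$ over all $E$ with center in $Z$. It is $-\infty$ if one of these $a_E$ is negative, which includes the case where some $\fa_i$ is zero, and it is $+\infty$ if $Z=\emptyset$.

A \emph{divisorial valuation} is a valuation $v=b\ord_E$ with $b$ a positive integer. We put $a_v=b\,a_E$, so that the mld is the infimum of the $a_v$. For the trivial valuation we put $a_v=0$.

Let $\Lambda$ be a lattice in an $n$-dimensional vector space over a discretely valued field. For a covariant or contravariant tensor $\theta$, let $\ord_\Lambda\theta$ be the least order of its coordinates in a basis of $\Lambda$. For an $r$-vector $\xi$ and an $n$-form $\Theta$, the contraction satisfies
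\begin{equation}\label{eq:contract}
\ord_\Lambda(\iota_\xi\Theta)=\ord_\Lambda\xi+\ord_\Lambda\Theta .
\end{equation}
For $v=b\ord_E$ and a rational tensor field $\theta$, put $v(\theta)=b\ord_\Lambda\theta$, where $\Lambda$ is the stalk of $T_Y(-\log E)$ at the generic point of $E$. A generator of $\det\cF_Y$ has order $-\epsilon(E)$ for this lattice. Hence
\begin{equation}\label{eq:a}
a_v(\cF,\Delta,\fa)=-v(\xi)-v(K_\cF+\Delta)-v(\fa).
\end{equation}

\begin{rmk}\label{rmk:weights}
Take coordinates at a general point of $E$, the first of which defines $E$. By \eqref{eq:a}, the monomial valuation $w$ with weights $(b,1,\dots,1)$ has $a_w\le b\,a_E+r$. So if $a_E<0$, then the mld is $-\infty$ at a general closed point of the center of $E$. Similarly, the blow-up of a general point of $X$ has log discrepancy at most $r$.
\end{rmk}

\subsection{Arcs and lattices}
An \emph{arc} is a $k$-morphism $\gamma\colon\Spec K[[t]]\to X$, where $K\supset k$ is a field. We extend $K$ freely and usually take it algebraically closed. The \emph{center} of $\gamma$ is the image of the closed point. We call $\gamma$ \emph{non-degenerate} if the generic point maps to $X_\sm$, and we put $\ord_\gamma g=\ord_t g(\gamma)$.

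A derivation $\eta\in\Der_k(K)$ acts on $K((t))$ coefficientwise. It defines a tangent vector $\eta\gamma$ at the $K((t))$-point $\gamma$.

\begin{lem}\label{lem:lattice}
Let $\gamma$ be a non-degenerate arc, and $\Lambda$ a $K[[t]]$-lattice of rank $n$ spanned by vectors of the form $\eta\gamma$. Then $v=\ord_\gamma$ is a divisorial or trivial valuation of $k(X)$, and $v(\xi)\ge\ord_\Lambda\xi$. Here $v(\xi)=0$ if $v$ is trivial.
\end{lem}

\begin{proof}
If $g(\gamma)=0$, then $dg$ vanishes on $\Lambda$. So the closure of the image of $\gamma$ has zero conormal space at its generic point, and $\gamma$ is dominant. Since $\eta$ does not decrease orders, $dg/g$ takes integral values on $\Lambda$ for all $g\in k(X)^*$.

Lift $\gamma$ to a resolution. As long as its center has codimension at least two, blow up this center near its generic point. Write a fixed non-zero rational $n$-form as $\Theta=h\,dy_1\wedge\dots\wedge dy_n$ in \'etale coordinates at the center. Each blow-up increases $v(h)$, while $v(h)\le\ord_\Lambda\Theta$. So the process stops, and $v$ is trivial or equal to some $b\ord_E$. Accordingly $\Lambda$ lies in $\gamma^*T_X$ or in $\gamma^*T_Y(-\log E)$, and the inequality follows.
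\end{proof}

\subsection{Wedges}
A \emph{wedge} is a $k$-morphism $\varphi\colon\Spec K[[s,t]]\to X$. We regard it as a family of discs with parameter $s$. Its \emph{special arc} is $\varphi(0,t)$. If $c$ is zero or a Puiseux series in $s$ of positive order, then $\varphi_c=\varphi(s,c+t)$ is an arc over $\overline{K((s))}$.

An arc is \emph{smoothable} if, after a field extension, it is the special arc of a wedge $\varphi$ that maps the complement of the closed point to $X_\sm$. Equivalently, the special arc is non-degenerate and all $\varphi_c$ have center in $X_\sm$. We call $\varphi$ a \emph{smoothing}. An arc with center in $X_\sm$ is smoothable.

\begin{lem}\label{lem:wedge}
\begin{itemize}
\item[(i)] Smoothability is preserved by composition with an injective local $k$-homomorphism $\sigma\colon K[[t]]\to K'[[t]]$.
\item[(ii)] Let $v$ be divisorial. If one arc $\gamma$ with $\ord_\gamma=v$ is smoothable, then so is every arc whose order function is a positive integral multiple of $v$. In this case we call $v$ \emph{smoothable}.
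\item[(iii)] Let $\gamma$ be an arc with center in $X_\sm$, not contained in a closed subset $B$. Then $\gamma$ is the special arc of a wedge $\varphi$ such that every $\varphi_c$ with center in $B$ has order function $\ord_G$ for a prime divisor $G\subset B$ of $X$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Field extensions in characteristic zero are formally smooth. So $\sigma$ extends to any extension of $K$, after enlarging $K'$. Apply it to a smoothing, whose coordinates lie in $K[[t]][[s]]$. The pull-back of the ideal of $\Sing X$ still contains a power of $(s,t)$.

(ii) Write $v=b\ord_E$ and $\widehat\cO_{Y,E}=k(E)[[y]]$. Let $\gamma$ be an arc with $\ord_\gamma=v$. The image of $k(E)$ lies in a coefficient field of $K[[t]]$, and $y$ is the $b$-th power of a uniformizer. Thus $\gamma$ is the arc $y\mapsto t^b$, up to a field extension and an isomorphism of complete local rings. The same holds for multiples of $v$, so (i) applies.

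(iii) In \'etale coordinates $y=(y_1,\dots,y_n)$, put $y(\varphi)=y(\gamma)+s\lambda$, where $\lambda_1,\dots,\lambda_n$ are new indeterminates. Let $\mathfrak p\ne0$ be the ideal of the center of $\varphi_c$. For $g\in\mathfrak p$, differentiating $g(\varphi(s,c))=0$ with respect to $\lambda_j$ gives
\[
s\,\frac{\partial g}{\partial y_j}+\frac{\partial c}{\partial\lambda_j}\,\frac{\partial g(\varphi)}{\partial t}=0\qquad\text{at }t=c.
\]
So the differentials of all $g\in\mathfrak p$ are proportional at the center, and $\mathfrak p$ has height one. A local generator $g$ has $dg\neq0$, and hence has order one along $\varphi_c$.
\end{proof}

\subsection{A finite-dimensional model}\label{ss:model}
We use a variant of Drinfeld's model for the deformations of an arc \cite{Dri}. Let $X$ be affine. A \emph{chart} consists of a finite morphism $x=(x_1,\dots,x_n)\colon X\to\A^n$ and a function $y\in\cO(X)$ that generates $k(X)$ over $k(x)$. Let $f(x,Y)$ be the minimal polynomial of $y$, and $\delta\in k[x]$ its discriminant. Then
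\[
\delta\in(f,f_Y),\qquad \delta\,\cO(X)\subset k[x,y],\qquad \Sing X\subset\{\delta=0\}.
\]
For a given smooth point, general linear projections give a chart whose $\delta$ does not vanish there.

Let $A$ be a $k$-algebra that is complete with respect to a non-zero-divisor $Q$, and let $N\ge3$. Suppose that $\delta(\bx)\mid Q$ and $Q^N\mid f(\bx,\by)$ for some $(\bx,\by)\in A^{n+1}$. Then $f_Y(\bx,\by)\mid Q$. By Newton's method, $f(\bx,Y)$ has a unique root congruent to $\by$ modulo $Q^2$, and this root is congruent to $\by$ modulo $Q^{N-1}$. If $A$ is a normal domain, the root defines a morphism $\Spec A\to X$. Since $\delta\,\cO(X)\subset k[x,y]$, we obtain the following for such $A$.
\begin{itemize}
\item[($*$)] If $\varphi\colon\Spec A\to X$ satisfies $\delta(\varphi)\mid Q$, then any change of $x(\varphi)$ by multiples of $Q^N$ lifts to a morphism congruent to $\varphi$ modulo $Q^{N-2}$.
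\end{itemize}

Fix $e\ge0$ and $N\ge3$, and put $d=N(e+1)$. For a $k$-algebra $R$, let $\cM(R)$ be the set of triples $(q,\bx,\by)$ with the following properties.
\begin{itemize}
\item $q\in R[t]$ is monic of degree $e$. We put $Q=tq$ and $A_R=\varprojlim R[t]/(Q^j)$.
\item $\bx\in R[t]^n$ has degree less than $d$, and $\delta(\bx)\in qA_R^*$.
\item $\by\in A_R$ and $f(\bx,\by)=0$.
\end{itemize}
The root $\by$ is determined by its class modulo $Q^3$. The classes that occur are the solutions modulo $Q^3$ which agree modulo $Q^3$ with the root they determine. This is a closed condition, so $\cM$ is a scheme of finite type. The morphism $\bx\colon\cM\to\A^{nd}$ is quasi-finite.

A $K$-point of $\cM$ gives an arc at each root of $Q$. A $K[[s]]$-point gives a wedge at each root of $Q|_{s=0}$.

Conversely, let $\Spec R[t]/(Q^N)\to X$ be a morphism under which $\delta$ becomes $q$ times a unit. It gives an $R$-point of $\cM$, its \emph{truncation}: take for $\bx$ the representative of degree less than $d$, and solve for $\by$. In particular we can truncate finitely many arcs or wedges placed at distinct points of $K$, one of which is $0$. Here $q$ is the product of the Weierstrass polynomials of $\delta$. By ($*$), truncation does not change these arcs or wedges modulo $Q^{N-2}$. If we deform each arc of $z\in\cM(K)$ by a wedge and truncate, we obtain a $K[[s]]$-point whose special point is $z$.

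\begin{lem}\label{lem:trans}
\begin{itemize}
\item[(i)] If $\gamma$ is smoothable and $\ord_\gamma\delta=e<\infty$, then every arc congruent to $\gamma$ modulo $t^{3(e+1)}$ is smoothable.
\item[(ii)] Let $\varphi$ be a wedge with non-degenerate special arc $\gamma$. If all $\varphi_c$ are smoothable, then so is $\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\gamma_1$ be such an arc, $\varphi$ a smoothing of $\gamma$, and $q$ the Weierstrass polynomial of $\delta(\varphi)$. With $Q=tq$, add $Q^3\,(x(\gamma_1)-x(\gamma))/t^{3(e+1)}$ to $x(\varphi)$ and apply ($*$). The new wedge has special arc $\gamma_1$, by the uniqueness of the root. It agrees with $\varphi$ on $\{Q=0\}$, and $\delta$ does not vanish elsewhere. So it is a smoothing.

(ii) The question is local on $X$. Choose a chart with $e=\ord_\gamma\delta<\infty$, and $N\ge8$. Let $\cM^\circ\subset\cM$ be the set of points all of whose arcs have center in $X_\sm$. It is constructible, since $\ord g=\ord(\delta g)-\ord\delta$ and $\delta g\in k[x,y]$ for $g\in\cO(X)$. A point all of whose arcs are smoothable lies in the closure of $\cM^\circ$, as we see by truncating smoothings.

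By (i), this applies to the generic point of the truncation of $\varphi$. Hence its special point $z$ also lies in the closure of $\cM^\circ$. A formal curve through $z$ with generic point in $\cM^\circ$ gives a smoothing of the arc of $z$. By (i) again, $\gamma$ is smoothable.
\end{proof}

\subsection{Three quoted results}
\begin{thm}[{\cite[Theorem 1.1]{Xu}, \cite[Corollary 6.2]{CT}}]\label{thm:free}
Let $V$ be a klt Fano variety of positive dimension. There is a non-constant morphism $\PP^1\to V_\sm$ along which $T_V$ is globally generated.
\end{thm}

By the Lefschetz principle, the statement over $\C$ implies it over every $k$.

\begin{thm}[Campana--P\u{a}un]\label{thm:CP}
Let $(S,B)$ be a complex projective lc pair with rational coefficients and $K_S+B$ pseudo-effective. Then every torsion-free quotient of a tensor power of the orbifold cotangent sheaf of $(S,B)$ has non-negative degree over a general complete intersection curve of $S$.
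\end{thm}

This is \cite[Theorem 1.3]{CP}, applied to a log resolution whose exceptional divisors are given coefficient one. We only need coefficients of the form $1-1/m$ or $1$. In that case the orbifold cotangent sheaf is, outside a set of codimension two, the pull-back of $\Omega^1(\log\lfloor B\rfloor)$ from the root stack to an adapted cover.

For the last result, let $K$ be a differentially closed field of characteristic zero, with derivation $a\mapsto a'$ extended coefficientwise to $K((t))$. We consider first-order formulas about the differential field $K((t))$, its differential residue field $K$ and its ordered value group $\Z$. Let $\operatorname{ac}$ denote the leading coefficient of a series.

\begin{thm}[{Scanlon \cite{Sca}; see \cite[Section 8.3]{ADH}}]\label{thm:QE}
A formula with free variables $y$ in $K((t))$ and $m$ in $\Z$ is equivalent to a Boolean combination of formulas about $(\operatorname{ac}P_i(y))_i$ in the differential field $K$ and formulas about $((\ord P_i(y))_i,m)$ in $\Z\cup\{\infty\}$. Here the $P_i$ are finitely many differential polynomials over $\Q$.
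\end{thm}

\section{Semi-continuity problems on klt varieties}
\subsection{Smoothing multiples of arcs}
\begin{thm}\label{thm:smooth}
Let $\gamma$ be a non-degenerate arc on a klt variety $X$. Then $\gamma(t^m)$ is smoothable for some $m\ge1$.
\end{thm}

The proof requires two lemmas. The first transfers smoothings along a morphism.

\begin{lem}\label{lem:push}
Let $\psi\colon Z\to X$ be a dominant, generically finite morphism of normal varieties. Assume that $\ord_G|_{k(X)}$ is smoothable on $X$ for every prime divisor $G\subset Z$. If $\gamma$ is a smoothable arc on $Z$ and $\psi\gamma$ is non-degenerate, then $\psi\gamma$ is smoothable.
\end{lem}

\begin{proof}
Suppose first that the center of $\gamma$ is smooth. Take the wedge $\varphi$ of Lemma \ref{lem:wedge} (iii) for $B=\psi^{-1}(\Sing X)$, and apply Lemma \ref{lem:trans} (ii) to $\psi\varphi$. In general, let $\varphi$ be a smoothing of $\gamma$. All $\psi\varphi_c$ are smoothable by the first case, and Lemma \ref{lem:trans} (ii) applies again.
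\end{proof}

Recall that a \emph{Koll\'ar component} over a closed point $x\in X$ is a prime divisor $E$ that is the fiber over $x$ of a projective birational morphism $Y\to X$, isomorphic away from $x$, such that $(Y,E)$ is plt and $-E$ is ample over $X$.

\begin{lem}\label{lem:kollar}
Let $E$ be a Koll\'ar component over a klt variety $X$ of dimension at least two. Then some multiple of $\ord_E$ is smoothable.
\end{lem}

\begin{proof}
We may assume that $X$ is affine. Put $I_j=\{g\mid\ord_Eg\ge j\}$ and $\mathcal X=\Spec\bigoplus_{j\in\Z}I_ju^{-j}$. This is a flat $\Gm$-equivariant family over the $u$-line with general fiber $X$. Its special fiber $X_0=\Spec R$, where $R=\bigoplus I_j/I_{j+1}$, is the orbifold cone over the log Fano pair $(E,\operatorname{Diff}_E(0))$, and it is klt \cite[Section 2.4]{LX}.

Put $V=\Proj R[z]$ with $\deg z=1$. The action of $\Gm$ on $X_0\times\A^1$ is free in codimension one. Hence $V$ is klt and $-K_V\sim_\Q(a_E(T_X)+1)\{z=0\}$ is ample. Take a free curve $h\colon\PP^1\to V_\sm$ by Theorem \ref{thm:free}, and replace it by its generic deformation, defined over an extension $K$ of $k$. By \cite[II.3]{Kol96}, $h$ then sends $(0:1)$ to the generic point of $V$, and its image lies in the locus over which the action is free. So $h$ lifts to $X_0\times\A^1$, and projection gives a morphism
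\[
h_0\colon\A^2\setminus0\to (X_0)_\sm,\qquad h_0(\lambda s,\lambda t)=\lambda^b\cdot h_0(s,t),
\]
for some $b>0$. No non-zero homogeneous element of $R$ vanishes at $h_0(0,1)$.

The equivariant bundle $h_0^*T_{X_0}$ descends to a bundle $\mathcal T$ on $\PP^1$. It is a quotient of an extension of $h^*T_V$ by $\cO$, so it is nef. Give $u$ weight $-b$. We extend $h_0$ successively to equivariant morphisms
\[
(\A^2\setminus0)\times\Spec K[u]/(u^{j+1})\to\mathcal X
\]
over the $u$-line. The family is smooth along the image, so the obstruction lies in $H^1(\PP^1,\mathcal T(jb))$, which is zero.

In the limit, for $g\in I_j$ the function $gu^{-j}$ pulls back to $\sum_{i\ge0}g_i(s,t)u^i$, where $g_i$ is a form of degree $b(j+i)$. Setting $u=1$ defines a wedge $\varphi$ with $g(\varphi)=\sum g_i$. The form $g_0$ is the pull-back by $h_0$ of the class of $g$ in $I_j/I_{j+1}$. So the special arc of $\varphi$ has order function $b\ord_E$.

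The initial forms of the ideal of $\Sing X$ define a subset of $\Sing X_0$. Hence their pull-backs have no common zero on $\A^2\setminus0$. Therefore $\varphi$ is a smoothing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We use induction on $n$, for all ground fields. The case $n\le1$ is trivial. We may assume that $X$ is affine.

First consider a divisorial valuation $w$ whose center on an affine klt variety $Z$ of dimension $n$ is not a closed point. We claim that a multiple of $w$ is smoothable. Take an arc with order function $w$, and a function $h$ that is non-constant on its center. The subfield $k(h)\subset K[[t]]$ lies in a coefficient field. So the arc becomes an arc on the geometric generic fiber of $h\colon Z\to\A^1$. The components of this fiber are klt of dimension $n-1$, and its singular locus is the preimage of $\Sing Z$. The induction hypothesis proves the claim.

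We now descend along a minimal model program, as is done for rational curves in \cite{Xu} and \cite{CT}. Let $Y_0\to X$ be a projective log resolution, isomorphic over $X_\sm$, with reduced exceptional divisor $D_0$. Since $X$ is klt, a $(K_{Y_0}+D_0)$-MMP over $X$ with scaling contracts all of $D_0$ in finitely many steps \cite{BCHM}, \cite[Theorem 2.3]{Fuj}. Let $(Y_i,D_i)$ be the resulting $\Q$-factorial dlt pairs. We show by descending induction on $i$ that for every component $G$ of $D_i$, a multiple of $\ord_G$ is smoothable on $X$.

Only a step $Y_i\to Y_{i+1}$ that contracts a divisor $F$ needs an argument. Choose $m$ such that $m\ord_G$ is smoothable for all components $G$ of $D_{i+1}$. On an affine open set $U\subset Y_{i+1}$ meeting the image of $F$, write $m'G=\dv g_G$. Let $Z$ be the normalization of $U$ in the field obtained by adjoining $mm'$-th roots of all $g_G$. The cover $Z\to U$ has ramification index $m$ along $D_{i+1}$ and no other branch divisor. So $Z$ is klt, and $Z\to X$ satisfies the assumption of Lemma \ref{lem:push}. By that lemma, it suffices to smooth on $Z$ a multiple of $\ord_{F'}$, for a divisor $F'$ above $F$.

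If the center of $F'$ is not closed, this is the claim above. Otherwise, let $Z'$ be the normalization of $Y_i|_U$ in $k(Z)$. The pair $(Y_i,F+(1-\frac1m)(D_i-F))$ is plt, and the boundary of its crepant pull-back to $Z'$ is the reduced preimage of $F$. Hence the components of this preimage are disjoint. The pull-back of $-F$ is ample over $Z$, and $Z'\to Z$ has connected fibers. So $F'$ is a Koll\'ar component over a neighborhood of its center, and Lemma \ref{lem:kollar} applies.

Finally, choose $m$ that works for all components of $D_0$. Lift $\gamma$ to $Y_0$. Near its center, adjoin $m$-th roots of the equations of these components. The resulting cover is smooth and $\gamma(t^m)$ lifts to it. Lemma \ref{lem:push} finishes the proof.
\end{proof}

\subsection{Specialization of valuations}
Let $C$ be a smooth affine curve, $0\in C$ a closed point, and $u$ a local parameter at $0$. A divisorial valuation $v$ over $X\times C$ that is trivial on $k(C)$ is a divisorial valuation over $X_{k(C)}$. We compute $a_v$ and the orders of tensors on the latter variety.

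\begin{thm}\label{thm:spec}
Let $\cF$ be a foliation on an affine klt variety $X$, such that positive multiples of $K_X$ and $K_\cF$ are principal. Let $v$ be as above, and assume that the closure of its center meets $X\times\{0\}$. Let $\cG\subset\cO(X\times C)$ be a finite set of non-zero functions. Then there is a divisorial or trivial valuation $v_0$ with center on $X$ such that
\[
a_{v_0}(\cF)\le a_v(\cF),\qquad v_0(g|_{X\times\{0\}})\ge v(g)\quad(g\in\cG).
\]
\end{thm}

\begin{proof}
Write $v=b\ord_E$. Fix finitely many charts whose discriminants have no common zero on $X_\sm$, and add these discriminants to $\cG$. Take a smooth affine birational model $V\to X\times C$ on which $E$ is a smooth principal divisor. Enlarge $\cG$ so that generators of $\cO(V)$ and an equation of $E$ are ratios of elements of $\cG$. Then remove from $V$ the components other than $E$ of the divisors of all $g\in\cG$.

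Consider an arc on $X$ over $K$, together with a $K$-point of $C$ lying over the generic point. We say that it has \emph{type $v$} if every $g\in\cG$ has order $v(g)$ along it. By construction, this holds exactly when it lifts to $V$ with contact order $b$ along $E$.

Consider a wedge $\varphi$ on $X$, together with a dominant morphism $\tau\colon\Spec K[[s]]\to C$ with center $0$. We call it \emph{admissible} if its special arc is non-degenerate, $\varphi_0$ has type $v$, and $\varphi_c$ is smoothable for all $c\ne0$.

\smallskip
\emph{Step 1. Admissible wedges exist.}
Take a log resolution of $X\times C$, of $X\times\{0\}$ and of the elements of $\cG$, on which $E$ is a component of the normal crossing divisor. By properness, $E$ contains a point over $X\times\{0\}$. Choose adapted coordinates there, the first of which defines $E$, and set them equal to $(st^b,s,\dots,s)$. After multiplying $s$ by a unit, $u$ becomes a power of $s$. We get a wedge $\psi$ on $X$ and a morphism $\tau(s)$ to $C$. Under them, each $g\in\cG$ becomes $t^{v(g)}$ times a power of $s$ times a unit.

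Regard $\psi$ as an arc in the variable $s$ over $k((t))$. It is non-degenerate, so $\psi(s^m,t)$ is smoothable for some $m$ by Theorem \ref{thm:smooth}. Choose $M>\max_{g\in\cG}v(g)$, and take
\[
\varphi(s,t)=\psi\bigl((s^M-t^M)^m,\,t\bigr)
\]
together with $\tau(s^{Mm})$. The special arc is non-degenerate. The arc $\varphi_0$ has type $v$, because $\varphi\equiv\psi(s^{Mm},t)$ modulo $t^M$. Any other $\varphi_c$ with singular center has $c^M=s^M$. Such an arc is obtained from the smoothable arc $\psi(s^m,t)$ by an injective local homomorphism, so it is smoothable by Lemma \ref{lem:wedge} (i).

\smallskip
\emph{Step 2. A family of large dimension.}
Choose an admissible wedge and one of our charts so that the order $e$ of $\delta$ along the special arc is as small as possible. Form the scheme $\cM$ of Section \ref{ss:model} with $N\gg0$. Put
\[
\Theta=dx_1\wedge\dots\wedge dx_n,\qquad A=v(\Theta)-v(\dv\Theta).
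\]
The divisor $\dv\Theta$ on $X$ is effective, is supported in $\{\delta=0\}$, and has a principal multiple. For $z\in\cM$, let $\kappa(z)$ be the sum of its orders along the arcs of $z$. By Weierstrass preparation, $\kappa(z)$ is invariant under specialization. It is bounded independently of $N$.

Truncating our wedge gives a $K[[s]]$-point of $\cM\times C$. Let $(z_0,0)$ be its special point, and put $\kappa=\kappa(z_0)$. At its generic point, the arc at $0$ has type $v$, and the other arcs are smoothable by Lemma \ref{lem:trans} (i).

We pass to a more generic point twice, keeping the point of $C$ and using the constant wedge at the root $0$. First we truncate smoothings of the other arcs. Then we truncate the wedges of Lemma \ref{lem:wedge} (iii) for $B=\{\delta=0\}$. We reach a point $z$ of $\cM\times C$ that specializes to $(z_0,0)$. Its arc at $0$ has type $v$. Its other arcs are transversal to components $G_1,\dots,G_l$ of $\{\delta=0\}$ at their generic points, with repetitions allowed.

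For distinct non-zero $c_1,\dots,c_l$, put $q=t^{v(\delta)}\prod(t-c_j)^{\ord_{G_j}\delta}$ and $Q=tq$. Let $S$ be the $k(C)$-scheme that parametrizes the $c_j$ together with the following jets on the subscheme $\{Q^N=0\}$:
\begin{itemize}
\item at $0$, a jet on $V_{k(C)}$ with contact order $b$ along $E$;
\item at $c_j$, a jet on $X$ transversal to $G_j$, at a point where $X$ and the reduced divisor $\{\delta=0\}$ are smooth.
\end{itemize}
The scheme $S$ is smooth. Truncation maps it to $\cM\times C$, and $z$ is in the image. Let $\cN$ be the closure of the image of a component of $S$ that contains a preimage of $z$. Then $\cN$ contains $(z_0,0)$. At the generic point of $\cN$, the arc at $0$ has type $v$ and the other arcs have smooth centers.

Fix the $c_j$, and consider the differential of the map from $S$ to $\A^{nd}$ given by $x$ modulo $Q^N$. The source is spanned by jets of logarithmic vector fields along $E$ and the $G_j$. Along the corresponding arcs, the logarithmic tangent lattices have colength $v(\Theta)$ and $1+\ord_{G_j}(\dv\Theta)$ in the pull-back of $T_{\A^n}$. These numbers add up to $A+l+\kappa$. So the differential has rank at least $nd-A-l-\kappa$. The $c_j$ are determined by $q$ up to finitely many choices, and they contribute $l$ more parameters. Therefore
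\begin{equation}\label{eq:dim}
\dim\cN_{k(C)}\ge nd-A-\kappa .
\end{equation}

\emph{Step 3. The valuation $v_0$.}
Let $Z$ be a component through $z_0$ of the fiber of $\cN$ over $0$. Then $\dim Z=\dim\cN_{k(C)}$. Put $K=\overline{k(Z)}$. Take the local ring of the normalization of $\cN$ at a point over the generic point of $Z$, and embed it in $K[[s]]$ so that $u$ is a power of $s$. From now on, $\varphi$ denotes the wedge at the root $0$ of this $K[[s]]$-point, and $\gamma$ its special arc.

The wedge $\varphi$ is admissible, and $\varphi^{-1}(\Sing X)\subset\{t=0\}$. By the minimality of $e$, we have $q=t^e$ on $Z$. Hence $\ord_\gamma(\dv\Theta)=\kappa$. Each $g\in\cG$ pulls back to a multiple of $t^{v(g)}$ in $K[[s,t]]$. So $v_0=\ord_\gamma$ satisfies $v_0(g|_{X\times\{0\}})\ge v(g)$.

The coefficients of $\bx=x(\gamma)$ generate a field of transcendence degree $\dim Z$ over $k$. By \eqref{eq:dim}, the vectors $\eta\bx$ with $\eta\in\Der_k(K)$ form a subspace of codimension at most $A+\kappa$ in $(K[t]/t^d)^n$. Let $\Lambda\subset K[[t]]^n$ be their $K[[t]]$-span. For large $N$ we have $A+\kappa<d$. Then $\Lambda+t^dK[[t]]^n$ contains $t^{d-1}K[[t]]^n$, and by Nakayama's lemma it equals $\Lambda$. Thus $\Lambda$ has colength at most $A+\kappa$. We identify it with the span of the vectors $\eta\gamma$. By Lemma \ref{lem:lattice}, $v_0$ is divisorial or trivial, and we have
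\begin{equation}\label{eq:theta}
\ord_\Lambda\Theta-v_0(\dv\Theta)\le v(\Theta)-v(\dv\Theta).
\end{equation}

\emph{Step 4. The form defining $\cF$.}
Put $\omega=\iota_\xi\Theta$. Then $\dv\omega=\dv\Theta-K_\cF$, so $m\dv\omega=\dv h$ for some $m>0$ and $h\in k(X)$. The covariant tensor $\theta=\omega^{\otimes m}/h$ is regular on $X_\sm$.

Let derivations $\eta_i\in\Der_k(K)$ act on the coefficients of $K[[s,t]]$, and consider the function $\theta(\eta_1\varphi,\eta_2\varphi,\dots)$. It is regular outside $\{t=0\}$. The $\eta_i$ kill $k(C)$, and an equation of $E$ becomes $t^b$ times a unit along $\varphi_0$. So along $\varphi_0$ the vectors $\eta_i\varphi$ are sections of $T_{V_{k(C)}}(-\log E)$. As $V\setminus E$ maps to $X_\sm$, the function has order at least $v(\theta)$ along $\{t=0\}$. Hence it lies in $t^{v(\theta)}K[[s,t]]$. Setting $s=0$ gives $\ord_\Lambda\theta\ge v(\theta)$, that is,
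\begin{equation}\label{eq:omega}
\ord_\Lambda\omega-v_0(\dv\omega)\ge v(\omega)-v(\dv\omega).
\end{equation}
Subtract \eqref{eq:omega} from \eqref{eq:theta} and use \eqref{eq:contract}. We obtain
\[
-\ord_\Lambda\xi-v_0(K_\cF)\le-v(\xi)-v(K_\cF)=a_v(\cF).
\]
The left-hand side is at least $a_{v_0}(\cF)$ by Lemma \ref{lem:lattice}.
\end{proof}

\section{Semi-continuity problems on normal varieties}
\subsection{Proof of Proposition \ref{prop:model}}
We may assume that $n\ge2$. Start with a projective log resolution of $X$, with its reduced exceptional divisor as boundary, and run the MMP over $X$ with scaling of an ample divisor. By \cite[Theorem 2.3]{Fuj}, after finitely many steps we reach $\pi\colon Y\to X$ with the following properties. The pair $(Y,E)$ is $\Q$-factorial and dlt, where $E=\sum E_j$ is the reduced exceptional divisor, and $K_Y+E$ is a limit of movable divisors over $X$. In particular $Y$ is klt.

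Let $\cF$ and $\Delta$ be given. Put $L=K_{\cF_Y}+\sum\epsilon(E_j)E_j$ and $G=\sum a_{E_j}(\cF,\Delta)E_j$. Then
\[
L+\pi_*^{-1}\Delta=\pi^*(K_\cF+\Delta)+G.
\]
Suppose that the positive part $G^+$ is non-zero, and let $d$ be the dimension of its image. Cut $Y$ by the pull-backs of $d$ very general hyperplane sections of $X$, and by $n-d-2$ general very ample divisors. On the resulting surface, $G^+$ is a non-zero exceptional divisor. So it has negative square, and one of its curves $C$ satisfies $G\cdot C<0$. Hence $L\cdot C<0$. The curve $C$ is a general complete intersection curve in a component $S$ of a very general fiber of some $E_j\to\pi(E_j)$.

By adjunction, $(K_Y+E)|_S=K_S+B$ with $(S,B)$ dlt. This divisor is pseudo-effective, since $K_Y+E$ is a limit of movable divisors and $S$ is very general.

We use the description of dlt pairs in codimension two \cite[Section 3.3]{Kol13}. Outside a set of codimension three, $Y$ is the coarse space of a smooth Deligne--Mumford stack $\mathcal Y$, isomorphic to $Y$ in codimension one, on which $E$ has simple normal crossings. Outside a set of codimension two in $S$, the preimage $\mathcal S$ of $S$ is the root stack given by the fractional part of $B$.

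The residue sequence of $E_j$ and the conormal sequence of the fiber give a filtration of $\Omega^1_{\mathcal Y}(\log E)|_{\mathcal S}$. Its graded pieces are $\Omega^1_{\mathcal S}(\log\lfloor B\rfloor)$ and trivial bundles. Contraction with $\xi$ gives a map $\Omega^r_{\mathcal Y}(\log E)\to\cO(L)$. It is surjective at the generic point of $E_j$, and hence non-zero on $\mathcal S$. So for some $i\ge0$ there is a non-zero map
\[
\Omega^i_{\mathcal S}(\log\lfloor B\rfloor)\to\cO(L)|_{\mathcal S}.
\]
Theorem \ref{thm:CP}, applied to its image, gives $L\cdot C\ge0$. This is a contradiction. \qed

\subsection{Constructibility}
Let $X$ be affine. Choose regular functions $x=(x_1,\dots,x_r)$ and $z=(z_1,\dots,z_{n-r})$ that are \'etale coordinates on a smooth dense affine open set $X^\circ$, on which $\cF$ is spanned by regular vector fields
\[
D_i=\frac{\partial}{\partial x_i}+F_i\cdot\frac{\partial}{\partial z}\qquad(1\le i\le r).
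\]
These fields commute. We take $\xi=D_1\wedge\dots\wedge D_r$.

Let $T$ be an affine variety, and let $g_1,\dots,g_l\in\cO(X\times T)$ be non-zero on every $X\times\{p\}$. For $p\in|T|$, let $\Gamma(p)$ be the set of $(a,m)\in\Z\times(\Z^l\setminus0)$ for which there is a divisorial valuation $v$ with center on $X$ such that
\[
-v(\xi)\le a,\qquad v((g_j)_p)=m_j\quad(1\le j\le l).
\]

\begin{prop}\label{prop:constr}
There is a finite partition of $T$ into constructible sets, on each of which $\Gamma(p)$ is constant.
\end{prop}

\begin{proof}
Call a field \emph{small} if its cardinality is at most that of $\C$. Let $K$ be a differentially closed field containing $\C$ in its constants, which is saturated and strongly homogeneous over small subfields. We describe $\Gamma(p)$ by a formula about $K((t))$.

Write $\exists^{\rm gen}u\;\Phi(u)$ for the first-order statement that every element of $K$ is a sum of two residues of elements $u\in K[[t]]$ satisfying $\Phi$. Suppose that the coefficients of the parameters of $\Phi$ lie in a small differential subfield $K_0$. Then this statement holds if and only if $\Phi$ has a solution whose residue is differentially transcendental over $K_0$. Indeed, a sum of two differentially algebraic elements is differentially algebraic. Conversely, the automorphisms of $K$ over $K_0$ act on $K((t))$ and preserve $\Phi$. They permute the differentially transcendental elements transitively, and every element of $K$ is a sum of two such elements.

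Lift the $D_i$ to the bundle $P=X^\circ\times\mathrm{GL}_{n-r}$ of frames in the $z$-direction, by $D_iM=(\partial F_i/\partial z)M$. The lifts commute and span a foliation $\widetilde\cF$. Call $\gamma\in X(K[[t]])$ a \emph{trajectory} if it lifts to a point $(\gamma,M)\in P(K((t)))$ whose coefficientwise derivative $(\gamma',M')$ is tangent to $\widetilde\cF$. Let $\Psi(p,a,m)$ be the formula
\[
\exists\rho_1,\dots,\rho_r\ \ \exists b_1\ \exists^{\rm gen}u_1\ \cdots\ \exists b_r\ \exists^{\rm gen}u_r\ \ \exists\gamma
\]
followed by the conditions that $\gamma$ is a trajectory and that
\[
\te</br>xtstyle\sum_i\ord\rho_i\le a,\qquad x_i(\gamma)=b_i+\rho_iu_i,\qquad \ord g_j(\gamma,p)=m_j .
\]
Here $\rho_i\ne0$ and $b_i$ range over $K((t))$. Let $K_i$ be the differential field generated over $\C$ by the coefficients of all $\rho_j$ and of $b_1,u_1,\dots,u_{i-1},b_i$. Then $\Psi$ says that these conditions can be met with each residue $\bar u_i$ differentially transcendental over $K_i$.We cla im that, for $p\in|T|$ and $m\neq0$, the formula $\Psi(p,a,m)$ holds if and only if $(a,m)\in\Gamma(p)$. We write $g_j$ for $(g_j)_p$.

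\smallskip
\emph{From a valuation to a trajectory.}
Let $v=b\ord_E$. Take analytic coordinates at a general point of $E=\{y_1=0\}$, and replace $y_1$ by $t^by_1$ with the new $y_1$ near $1$. This gives a holomorphic family $H$ of maps from an $n$-dimensional polydisc to $X$, with parameter $t$. For $t\ne0$ these are local isomorphisms into $X^\circ$, and $g_j(H)$ is $t^{m_j}$ times a unit. The coordinate fields of the polydisc form a basis of the pull-back of $T_Y(-\log E)$.

Near a general point of $\{t=0\}$, the saturated pull-back of $\cF$ is a family of regular foliations. By the Frobenius theorem with a parameter, there are coordinates $(w,\lambda)=(w_1,\dots,w_r,\lambda)$ in which its leaves are given by fixing $\lambda$ and $t$. The determinant $\det(\partial x_i/\partial w_j)$ has order $-v(\xi)$ in $t$. The matrix $M=\partial z/\partial\lambda$, taken with $x$ fixed, lifts these leaves to leaves of $\widetilde\cF$ for $t\neq0$. It is meromorphic, with poles only along $\{t=0\}$.

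Fix a general $\lambda$. After changing the coordinates $w$ near a general point, we may assume that
\[
x_i=b_i(w_1,\dots,w_{i-1},t)+t^{e_i}w_i\qquad(1\le i\le r).
\]
Indeed, suppose that this is done for the indices less than $i$. Let $e_i$ be the first exponent of $t$ whose coefficient in $x_i$ depends on $w_i,\dots,w_r$. Let $b_i$ be the sum of the earlier terms, and take $(x_i-b_i)/t^{e_i}$ as the next coordinate. Comparing determinants gives $\sum e_i=-v(\xi)$.

Adjoin indeterminates $w_i',w_i'',\dots$ to the field of meromorphic germs in $w$, and differentiate by the chain rule. This small differential field embeds in $K$ over $\C$. The expansion of $H$ in $t$ is then a trajectory. It satisfies $\Psi$ with $\rho_i=t^{e_i}$ and $u_i=w_i$.

\smallskip
\emph{From a trajectory to a valuation.}
The derivation acts on $\Omega=\Omega_{K/\C}$ by $(f\,dg)'=f'dg+f\,dg'$. Let $\Omega_0\subset\Omega$ be the torsion submodule, consisting of the elements whose successive derivatives span a finite-dimensional $K$-space. Then $\Omega/\Omega_0$ has no non-zero finite-dimensional subspace that is stable under the derivation.

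One-forms on $P$ pull back by $(\gamma,M)$ to $\Omega((t))$, with $d$ applied coefficientwise. By Cartan's formula and the integrability of $\widetilde\cF$, the forms vanishing on $\widetilde\cF$ pull back to a finite-dimensional $K((t))$-space that is stable under the derivation. The leading coefficients of its image in $(\Omega/\Omega_0)((t))$ span a finite-dimensional stable subspace. So this image is zero. Consequently, every $\eta\in\Der_\C(K)$ that kills $\Omega_0$ gives a vector $(\eta\gamma,\eta M)$ tangent to $\widetilde\cF$.

The element $d\bar u_i$ is not torsion in $\Omega_{K/K_i}$. So there is a derivation $\eta_i$ that kills $\Omega_0$ and $K_i$ and satisfies $\eta_i\bar u_i=1$. The matrix $J=(\eta_ix_j(\gamma))$ is triangular, and $\ord\det J=\sum\ord\rho_i\le a$. Tangency means that
\[
\eta_iz(\gamma)=\sum_jJ_{ij}F_j(\gamma),\qquad \eta_iM=\sum_jJ_{ij}\frac{\partial F_j}{\partial z}(\gamma)\,M .
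\]

We now thicken $\gamma$ in the transversal directions. Let $\lambda=(\lambda_1,\dots,\lambda_{n-r})$ be new indeterminates, killed by the $\eta_i$. For $N\gg0$, Hensel's lemma gives an arc $\tilde\gamma$ on $X$ close to $\gamma$, with \'etale coordinates
\[
\bigl(x(\gamma),\ z(\gamma)+t^NM\lambda\bigr),
\]
and with $\ord_{\tilde\gamma}g_j=m_j$. Let $\Lambda$ be the lattice spanned by the $n$ vectors $\eta_i\tilde\gamma$ and $\partial\tilde\gamma/\partial\lambda_j$.

By Taylor's formula and the two equations above, the vector $\eta_i\tilde\gamma-\sum_jJ_{ij}D_j(\tilde\gamma)$ has zero $x$-components. Its $z$-components have order at least $2N-c$, with $c$ independent of $N$. For large $N$ it is therefore an integral combination of the columns $\partial\tilde\gamma/\partial\lambda_j$ of $t^NM$. Thus $\sum_jJ_{ij}D_j\in\Lambda$ for all $i$, and $\ord_\Lambda\xi\ge-a$. By Lemma \ref{lem:lattice}, the valuation $v=\ord_{\tilde\gamma}$ shows that $(a,m)\in\Gamma(p)$. It is non-trivial because $m\ne0$. This proves the claim.

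\smallskip
Apply Theorem \ref{thm:QE} to $\Psi$, treating the complex coefficients of our data as further free variables. On complex arguments, a differential polynomial takes the values of an ordinary polynomial. Such a value has order $0$ or $\infty$ and equals its leading coefficient. Differentially closed fields also have quantifier elimination. Hence $\{(p,a,m)\mid(a,m)\in\Gamma(p)\}$ is a finite union of products of a constructible subset of $|T|$ with a subset of $\Z^{1+l}$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Both parts are special cases of the next theorem.

\begin{thm}\label{thm:general}
Let $X,\cF,\Delta$ be as in Theorem \ref{thm:main}. Let $T$ be a variety, $\fA$ an $\R$-ideal sheaf on $X\times T$, and $W\subset X\times T$ a closed subset that is proper over $T$, with $W_p\ne X$ for all $p\in|T|$. Then
\[
|T|\to\R_{\ge0}\cup\{\pm\infty\};\qquad p\mapsto\mld_{W_p}(\cF,\Delta,\fA_p)
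\]
is lower semi-continuous and takes finitely many values.
\end{thm}

\begin{proof}
We may assume that $T$ is affine. Cover $X$ by finitely many affine open sets on which $K_\cF+\Delta$ is a real combination of divisors of regular functions. On each of them, consider these functions together with generators of the ideal of $W$ and of the factors of $\fA$. Stratify $T$ so that each function vanishes identically on all fibers over a stratum or on none, and discard those that vanish. By \eqref{eq:a}, the mld is determined by the corresponding sets $\Gamma(p)$. So by Proposition \ref{prop:constr}, it is constant on each member of a finite constructible partition of $T$.

By curve selection, we may now assume that $T=C$ is a smooth affine curve and that the mld has a constant value $c$ on $C\setminus\{0\}$. Given a real number $c'>c$, we must show that the value at $0$ is at most $c'$. If a factor of $\fA_0$ is zero, there is nothing to prove, so we exclude this case.

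All our varieties and sheaves are defined over a countable algebraically closed field $k_0$. Choose a point of $C$ that is not defined over $k_0$. There is a $k_0$-isomorphism $\C\cong\overline{\C(C)}$ that carries it to the geometric generic point. So there is a divisorial valuation $v$ over $X_{\overline{\C(C)}}$, with center in $W$, whose log discrepancy is less than $c'$. After a finite base change, $v$ is defined over $\C(C)$. Since $W$ is proper over $C$, the closure of its center meets $X\times\{0\}$. Replace $X$ by an affine neighborhood of a point of this intersection.

Let $\pi\colon Y\to X$ be as in Proposition \ref{prop:model}. Then
\[
\Delta_Y=\pi^*(K_\cF+\Delta)-K_{\cF_Y}=\pi_*^{-1}\Delta+\sum_j\bigl(\epsilon(E_j)-a_{E_j}(\cF,\Delta)\bigr)E_j
\]
is effective. The closure of the center of $v$ on $Y\times C$ contains a point $(y,0)$. Take an affine neighborhood $U$ of $y$ on which multiples of $K_Y$, of $K_{\cF_Y}$ and of the components of $\Delta_Y$ are principal. Let $\cG\subset\cO(U\times C)$ consist of equations for the multiples of the components of $\Delta_Y$, together with non-zero generators of the pull-backs of the ideal of $W$ and of the factors of $\fA$.

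Theorem \ref{thm:spec} gives a valuation $v_0$. It is positive on the ideal of $W_0$, so it is non-trivial and its center on $X$ lies in $W_0$. Moreover,
\begin{align*}
a_{v_0}(\cF,\Delta,\fA_0)&=a_{v_0}(\cF_Y)-v_0(\Delta_Y)-v_0(\fA_0)\\
&\le a_v(\cF_Y)-v(\Delta_Y)-v(\fA)<c'.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (i), take $T=X$, the diagonal as $W$, and the pull-back of $\fa$ by the first projection as $\fA$. For (ii), take $W=\{x\}\times T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Remark \ref{rmk:weights}, the mld is at most $\operatorname{rank}\cF$ at a general point. By Theorem \ref{thm:main} (i), the same bound holds at every point.

Let $E$ have negative log discrepancy. By the same remark, the mld is $-\infty$ at a general closed point of the center of $E$, and hence at all its closed points. So the closed points of all such centers form the set $\{x\mid\mld_x(\cF,\Delta,\fa)=-\infty\}$, which is closed.
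\end{proof}

\end{document}
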